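\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\W}{\mathcal W}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[Polynomial mixing without convexity]{Polynomial mixing of stochastic conservation laws and Hamilton--Jacobi equations without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that scalar conservation laws and Hamilton--Jacobi equations on the torus, driven by additive noise with a power-law spectrum, converge to equilibrium at a polynomial rate. No viscosity or convexity is assumed, and the dimension is arbitrary. The rate is obtained from a control problem with vanishing energy and a Lyapunov estimate. For the Hamilton--Jacobi equation, an irreducibility argument also gives the one force--one solution principle, whatever the long time behavior of the unforced equation.
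\end{abstract}
\maketitle

\section{Introduction}

Consider the following two inviscid equations on the torus $\T^d=\R^d/\Z^d$:
\begin{align}
\dd u+\dv A(u)\,\dd t&=\dd W_t,\label{CL}\\
\dd u+H(x,\nabla u)\,\dd t&=\dd W_t,\label{HJ}
\end{align}
where $W$ is a spatially regular Wiener process. The first equation is a contraction in $L^1$ and the second in the uniform norm. Neither contraction is strict, and there is no parabolic smoothing or linear damping of high frequencies.

Under convexity, the Lax--Oleinik formula gives a detailed ergodic theory. The one force--one solution principle was proved in \cite{EKMS} for the Burgers equation and in \cite{IK} for its Hamilton--Jacobi version in any dimension. Polynomial rates of mixing are in \cite{Bo13,Bo16}, and exponential convergence for kick forces is in \cite{IKZ}.

Much less is known without convexity. For \eqref{CL}, Debussche and Vovelle \cite{DV15} constructed an invariant measure for non-degenerate sub-cubic fluxes and proved its uniqueness for sub-quadratic ones; see also \cite{CP}. For \eqref{HJ}, Dirr and Souganidis \cite{DS} allow non-convex Hamiltonians, provided that the unforced equation has a unique attracting solution up to constants. This proviso can fail \cite{BS}. Both proofs wait for a long interval on which the noise is small. Such intervals are exponentially rare, and no rate is obtained. To our knowledge, it has remained open whether a polynomial rate holds when $d\ge2$, either for \eqref{CL} or for \eqref{HJ} with non-convex $H$.

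In this paper we answer this question positively for noises with a power-law spectrum. For \eqref{CL} we cover all fluxes in \cite{DV15} and all non-degenerate polynomial fluxes, including the multidimensional Burgers flux. For \eqref{HJ} we cover general Hamiltonians of quadratic growth. For polynomial fluxes and for \eqref{HJ}, the rate is uniform in the initial datum. We also prove the one force--one solution principle for \eqref{HJ} without the proviso of \cite{DS}.

Our proof of this principle follows the irreducibility scheme of Wang, Xiong and Xu \cite{WXX} for the Ginzburg--Landau equation. They obtain irreducibility by solving a control problem, realizing the control through finitely many modes of the noise, and bounding the remaining modes a priori. A Lyapunov estimate then leads to a rate. Their last step uses the strong Feller property, which is not available here. We obtain our rate by spreading a feedback control over a long time $T$. Since the dynamics does not expand distances, a feedback of strength $T^{-1}\log N$ on $N^d$ modes brings two solutions within a negative power of $N$. Its energy is small once $T$ is a large power of $N$.

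Feedback combined with Girsanov's theorem is the generalized coupling of \cite{Ha,Ma,BKS}, and controls with vanishing energy were studied for linear systems in \cite{PZ}. Our a priori estimates for \eqref{CL} adapt the averaging method of \cite{LPT,BD,DV15}, which we localize in the kinetic variable and make anisotropic.

We mention some related results in other settings. Polynomial mixing is proved in \cite{DZZ} for bounded domains with multiplicative noise, and in \cite{GL} for a viscous equation on the line. Viscous periodic equations are treated in \cite{MR,PS}, and noise in the flux in \cite{GS}.

Section 2 recalls the solution theory and states the main theorems. Section 3 solves the two control problems. Section 4 derives the a priori estimates for \eqref{CL} and proves the theorems.

\section{Stochastic conservation laws and Hamilton--Jacobi equations}

Write $\|\cdot\|_p$ for the norm of $L^p(\T^d)$ and $L^p_0$ for the functions in $L^p$ with zero mean. Put $D_zu=u(\cdot+z)-u$ for $z\in[-\frac12,\frac12]^d$. Let $\Gamma=2\pi\Z^d\setminus\{0\}$, and let $(e_k)_{k\in\Gamma}$ be the real trigonometric orthonormal basis of $L^2_0$. The noise is
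$$W_t=\sum_{k\in\Gamma}b_kB_k(t)e_k,$$
where the $B_k$ are independent Brownian motions. We assume that, for some $c,r>0$,
\begin{equation}\label{noise}
\sum_kb_k^2|k|^2<\infty,\qquad |b_k|\ge c|k|^{-r}.
\end{equation}
For probability measures on a Banach space $E$, set
$$\W(\mu_1,\mu_2)=\sup\big\{|\mu_1(\varphi)-\mu_2(\varphi)|:\ \varphi:E\to[0,1]\text{ is $1$-Lipschitz}\big\}.$$
Transition probabilities are denoted by $P_t(u_0,\cdot)$.

For \eqref{CL} we take $E=L^1_0$ and write $a=A'$. We assume one of the following conditions.
\begin{itemize}
\item[(P)] $A:\R\to\R^d$ is a polynomial, and $A_1'',\dots,A_d''$ are linearly independent.
\item[(D)] $A\in C^2$, $|a'(\xi)|\le C(1+\xi^2)$, and for some $b>0$,
$$\sup_{\tau\in\R,\,|\omega|=1}\big|\{\xi\in\R:|\tau+\omega\cdot a(\xi)|<\e\}\big|\le C\e^b,\qquad 0<\e\le1.$$
\end{itemize}
Condition (D) contains the hypotheses of \cite{DV15}. The Burgers flux $A(u)=(u^2/2,\dots,u^{d+1}/(d+1))$ satisfies (P).

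Let $W^n$ be the part of $W$ with $|k|\le n$. We shall use the parabolic approximation
\begin{equation}\label{par}
\dd u+\dv A(u)\,\dd t=\nu\Delta u\,\dd t+\dd W^n_t,\qquad 0<\nu\le1.
\end{equation}
The next theorem collects results from \cite{DV10,DV15}, \cite{GR} and \cite[Section 5.1]{DoV}.

\begin{thm}\label{known}
Let $A\in C^2$ have derivatives of polynomial growth.
\begin{enumerate}
\item For $u_0\in L^1_0$, Eq.~\eqref{CL} has a unique kinetic solution, with continuous paths in $L^1_0$. Two solutions satisfy $\|u_t-v_t\|_1\le\|u_0-v_0\|_1$ a.s., and $P_t$ is a Feller semigroup.
\item For smooth $u_0$, Eq.~\eqref{par} has a unique solution. It lies in $L^2(\Omega\times(0,T);H^1)$ and in $L^p(\Omega;C([0,T];L^p))$ for all $p<\infty$. For $\nu=1/n\to0$, it converges to the solution of \eqref{CL} in $L^1(\Omega\times(0,T)\times\T^d)$.
\end{enumerate}
\end{thm}

Our first result gives the rate for the conservation law.

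\begin{thm}\label{main1}
Assume \eqref{noise} and either {\rm(P)} or {\rm(D)}. There are $C,\kappa>0$ and a unique invariant probability measure $\pi$ of \eqref{CL} on $L^1_0$ such that
$$\W(P_t(u_0,\cdot),\pi)\le C(1+\|u_0\|_4^4)\,t^{-\kappa},\qquad u_0\in L_0^4,\ t\ge1.$$
Under {\rm(P)} we have, moreover,
$$\sup_{u_0\in L^1_0}\W(P_t(u_0,\cdot),\pi)\le Ct^{-\kappa},\qquad t\ge1.$$
\end{thm}

For \eqref{HJ} we take $E=C(\T^d)/\R$, identified with the continuous functions of zero mean and normed by $\osc u=\max u-\min u$. We assume that $H\in C^1(\T^d\times\R^d)$ and
\begin{equation}\label{ham}
|\nabla_xH|+|\nabla_pH|\le C(1+|p|),\qquad H\ge C^{-1}|p|^2-C,\qquad \sum_k|b_k||k|^2<\infty.
\end{equation}
An example is $H(p)=(|p|^2-1)^2/(1+|p|^2)$. Under \eqref{ham}, $W$ has paths in $C([0,T];C^2)$. A solution of \eqref{HJ} is $u=v+W$, where $v$ is a viscosity solution of
\begin{equation}\label{visc}
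\partial_tv+H(x,\nabla v+\nabla W_t)=0.
\end{equation}
The Hamiltonian in \eqref{visc} is Lipschitz in $x$ with constant $C(1+|p|)$. Hence the standard theory \cite{CIL} applies path by path. It gives existence, comparison (also with a continuous source), and continuous dependence on $W\in C([0,T];C^2)$. Extend $W$ to $t\in\R$, and let $\Phi_{s,t}:E\to E$ be the solution map, which is $1$-Lipschitz.

\begin{thm}\label{main2}
Assume \eqref{noise} and \eqref{ham}.
\begin{enumerate}
\item Almost surely, $\diam\Phi_{0,t}(E)\to0$ and $\diam\Phi_{-t,0}(E)\to0$ as $t\to\infty$. In particular, \eqref{HJ} has exactly one solution defined for all $t\in\R$, up to constants. Its law $\pi$ at any time is the unique invariant measure.
\item There are $C,\kappa>0$ such that $\sup_{u_0\in E}\W(P_t(u_0,\cdot),\pi)\le Ct^{-\kappa}$ for $t\ge1$.
\end{enumerate}
\end{thm}

We may take $\kappa<1$. Expanding the square and using the Markov property gives the following consequence.

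\begin{cor}
For \eqref{CL} under {\rm(P)}, and for \eqref{HJ}, every $1$-Lipschitz $\varphi:E\to[0,1]$ satisfies
$$\sup_{u_0\in E}\E\Big|\frac1T\int_0^T\varphi(u_t)\,\dd t-\pi(\varphi)\Big|^2\le CT^{-\kappa},\qquad T\ge1.$$
\end{cor}

\begin{rem}
The proofs give any $\kappa<\alpha/(2r+d+4)$, where $\alpha$ is the regularity exponent in Lemma \ref{reg} or Lemma \ref{holder}. We do not claim that this is optimal, and we do not know whether the rate is exponential. Our argument gives no rate when only finitely many modes are forced.
\end{rem}

\section{Control problems and irreducibility}

\subsection{A control problem with vanishing energy}
In this subsection the equation is either \eqref{par}, with smooth initial data, or \eqref{HJ}, and $\|\cdot\|$ is the norm of $E$. A \emph{control} is a bounded continuous adapted process $\phi$ with values in the span of finitely many forced modes. Put $|\phi|_W^2=\sum_kb_k^{-2}\langle\phi,e_k\rangle^2$. We write $u^\phi$ for the solution with $\phi\,\dd t$ added to the noise. It exists because, by Girsanov's theorem, the shifted noise has the original law under an equivalent measure.

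\begin{lem}\label{accr}
Let $\phi,\phi'$ be controls and $w=u^\phi-v^{\phi'}$. For every $\lambda\ge0$,
\begin{equation}\label{acc}
e^{\lambda t}\|w_t\|\le\|w_0\|+\int_0^te^{\lambda s}\|\lambda w_s+\phi_s-\phi'_s\|\,\dd s.
\end{equation}
\end{lem}

\begin{proof}
For \eqref{par}, the noise cancels in the equation for $w$. Testing with a regularized sign function gives
$$\frac{\dd}{\dd t}\|w\|_1\le\int\mathrm{sgn}(w)(\phi-\phi')\,\dd x\le\|\lambda w+\phi-\phi'\|_1-\lambda\|w\|_1.$$

For \eqref{HJ}, both $u^\phi-W$ and $v^{\phi'}-W$ solve an equation
$$\partial_tz+\lambda z+H(x,\nabla z+\nabla W)=f.$$
The two sources $f$ are continuous and differ by $\lambda w+\phi-\phi'$. Comparison gives \eqref{acc} with the maximum over $x$ in place of the norm. Exchange the two solutions and add.
\end{proof}

Let $F_N$ denote the product of $d$ Fej\'er kernels of order $N$, and also convolution with it. This kernel is nonnegative, has mass one, and has frequencies $|k|\le2\pi\sqrt d\,N$. Hence $F_N$ is a contraction on $E$. Moreover, for $0<\alpha<1$,
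\begin{equation}\label{fejer}
\int F_N(z)|z|^\alpha\,\dd z\le C_\alpha N^{-\alpha},\qquad |F_Nw|_W\le CN^{r+d/2}\|w\|.
\end{equation}
The second bound follows from \eqref{noise}, $\|F_N\|_2\le N^{d/2}$ and $\|w\|_1\le\|w\|$.

\begin{prop}\label{feedback}
Let $N\ge2$ and $T\ge N^{2r+d+4}$. For \eqref{par}, assume also that $n\ge2\pi\sqrt d\,N$. If $u,v$ are the solutions starting from $u_0,v_0$, then
\begin{multline*}
\W\big(P_T(u_0,\cdot),P_T(v_0,\cdot)\big)\le C\frac{\log N}N\|u_0-v_0\|\\
+\frac{\log N}T\,\E\int_0^T\big(\|u_t-F_Nu_t\|+\|v_t-F_Nv_t\|\big)\,\dd t,
\end{multline*}
where $C$ does not depend on $\nu$ or $n$.
\end{prop}

\begin{proof}
Put $\lambda=T^{-1}\log N$.

\emph{Step 1. The control.} We look for $\phi$ with $\phi=\lambda F_N(u-v^\phi)$ on $[0,T]$. Let $\phi^0=0$ and $\phi^{j+1}=\lambda F_N(u-v^{\phi^j})$. By \eqref{acc} with $\lambda=0$, each $\phi^j$ is a control, and
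$$\|\phi_t^{j+1}-\phi_t^j\|\le\lambda\int_0^t\|\phi^j_s-\phi_s^{j-1}\|\,\dd s.$$
So $\phi^j$ converges uniformly, and the limit $\phi$ is the required control.

Set $\tilde v=v^\phi$ and $w=u-\tilde v$. Then \eqref{acc} reads
$$e^{\lambda t}\|w_t\|\le\|w_0\|+\lambda\int_0^te^{\lambda s}\|w_s-F_Nw_s\|\,\dd s.$$
Since $\|w-F_Nw\|\le2\|w\|$, Gronwall's inequality gives $\|w_t\|\le e^{\lambda t}\|w_0\|\le N\|w_0\|$. Taking $t=T$ in the last display also gives
\begin{equation}\label{end}
\|w_T\|\le\frac{\|w_0\|}N+\mathcal R(u)+\mathcal R(\tilde v),\qquad \mathcal R(y):=\lambda\int_0^T\|y_t-F_Ny_t\|\,\dd t.
\end{equation}

\emph{Step 2. Its energy.} By \eqref{fejer} and the lower bound on $T$,
$$\int_0^T|\phi_t|_W^2\,\dd t\le CT\lambda^2N^{2r+d+2}\|w_0\|^2\le\e^2,\qquad \e:=C\frac{\log N}N\|w_0\|.$$
Let $\mathbb Q$ be the Girsanov measure under which the shifted noise has the original law. The relative entropy of $\PP$ with respect to $\mathbb Q$ is at most $\e^2/2$, and $\tilde v$ has the law of $v$ under $\mathbb Q$. By Pinsker's inequality,
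\begin{equation}\label{tv}
|\E\,G(\tilde v)-\E\,G(v)|\le\e
\end{equation}
for every measurable $[0,1]$-valued function $G$ of the path.

\emph{Step 3. Conclusion.} Let $\varphi:E\to[0,1]$ be $1$-Lipschitz. We use \eqref{end}, and \eqref{tv} for $G(y)=\varphi(y_T)$ and for $G=1\wedge\mathcal R$. This yields
$$|\E\varphi(u_T)-\E\varphi(v_T)|\le\E(1\wedge\|w_T\|)+\e\le\frac{\|w_0\|}N+\E\mathcal R(u)+\E\mathcal R(v)+2\e.\qedhere$$
\end{proof}

\subsection{Support of the noise}
The next lemma uses the splitting argument of \cite[Lemma 3.2]{WXX}.

\begin{lem}\label{supp}
Assume \eqref{noise} and \eqref{ham}. Let $h_t=\chi(t)g$, where $g$ is smooth with zero mean and $\chi$ is continuous with $\chi(0)=0$. For every $\eta>0$,
$$\PP\Big(\sup_{t\le2}\|W_t-h_t\|_{C^2}<\eta\Big)>0.$$
\end{lem}

\begin{proof}
By the maximal inequality for Brownian motion,
$$\E\sup_{t\le2}\|W_t-W^n_t\|_{C^2}\le C\sum_{|k|>n}|b_k||k|^2.$$
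Let $h^n$ be the part of $h$ with $|k|\le n$. For large $n$, the path $h-h^n$ has norm less than $\eta/3$, and so does $W-W^n$ with probability at least $1/2$. The process $W^n$ is a non-degenerate finite-dimensional Brownian motion, so it stays within $\eta/3$ of $h^n$ with positive probability. The two events are independent.
\end{proof}

\subsection{Irreducibility for the Hamilton--Jacobi equation}
We first need a H\"older bound that does not depend on the initial datum. The argument is the improvement of oscillation used in \cite{CS}. We include it to track the dependence on the noise.

\begin{lem}\label{holder}
There are $\alpha\in(0,1)$ and $C$ such that, for every continuous $u_0$, the solution of \eqref{visc} satisfies
$$\|v_1-\min u_0\|_{C^\alpha}\le C\,\Xi,\qquad \Xi:=1+\sup_{t\le1}\|\nabla W_t\|_\infty^2.$$
\end{lem}

\begin{proof}
By \eqref{ham}, there are a constant $\Lambda\ge1$ and $K=C\Xi\ge1$ such that, in the viscosity sense,
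\begin{equation}\label{two}
\partial_tv+\Lambda^{-1}|\nabla v|^2\le K,\qquad \partial_tv+\Lambda|\nabla v|^2\ge-K.
\end{equation}
The first inequality and the Hopf--Lax formula give
\begin{equation}\label{hl}
v(t,x)\le v(s,y)+\frac{\Lambda|x-y|^2}{4(t-s)}+K(t-s),\qquad s<t.
\end{equation}
The second gives $v\ge\min u_0-Kt$. Hence $|v-\min u_0|\le CK$ on $[\frac12,1]\times\T^d$.

Fix $r_0,\theta,\e>0$ with $36\Lambda r_0^2\le1$, $8\Lambda\theta\le r_0^2$ and $8\e<\theta$. Suppose that a periodic function $v$ satisfies \eqref{two} on $[-1,0]\times\R^d$ with $\e$ in place of $K$, and that $0\le v\le1$ on $[-1,0]\times\bar B_{2r_0}$. There are two cases.
\begin{itemize}
\item If $v(-1,y)\le\frac12$ for some $y\in\bar B_{2r_0}$, then \eqref{hl} gives $v\le\frac34$ on $[-\frac12,0]\times\bar B_{r_0}$.
\item Otherwise, put $\zeta=\theta(1-|x|^2/4r_0^2)-\theta(t+1)/4$. Then $\zeta\le v$ on the parabolic boundary of $[-1,0]\times\bar B_{2r_0}$, and $\partial_t\zeta+\Lambda|\nabla\zeta|^2<-\e$ inside. Therefore $v\ge\zeta\ge\theta/2$ on $[-1,0]\times\bar B_{r_0}$.
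\end{itemize}
In both cases the oscillation of $v$ on $[-\frac12,0]\times\bar B_{r_0}$ is at most $\sigma=1-\theta/2$. Up to an additive constant, $\sigma^{-1}v(t/4,\sqrt\sigma x/2)$ then satisfies the same hypotheses as $v$. Iterating, we get $|v(0,x)-v(0,0)|\le C|x|^\alpha$ on $B_{2r_0}$, where $(\sqrt\sigma/2)^\alpha=\sigma$.

Return to the original $v$, and let $K'=CK\ge K$ bound its oscillation on $[\frac12,1]\times\T^d$. The lemma follows by applying the above to $v(1+\e t,x_0+\sqrt{\e K'}x)/K'$ for each $x_0$.
\end{proof}

\begin{prop}\label{irred}
For every $\e>0$, $\PP(\diam\Phi_{0,3}(E)\le\e)>0$.
\end{prop}

\begin{proof}
By Lemma \ref{holder}, there is a compact set $\mathcal K\subset E$ with $\PP(\Phi_{0,1}(E)\subset\mathcal K)\ge\frac12$. Since the increments of $W$ are independent and $\e$ is arbitrary, it suffices to prove that $\PP(\diam\Phi_{0,2}(\mathcal K)\le8\e)>0$.

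\emph{Step 1. A deep well.} Represent the elements of $\mathcal K$ by functions with $u_0(0)=0$. By equicontinuity, there are a smooth $g\ge0$ with $g(0)=0$ and a constant $L$ such that $|u_0|\le\e+Lg$ for all $u_0\in\mathcal K$. Let $S_t$ be the unforced semigroup. By comparison,
$$S_1((j-L)g)-\e\le S_1(u_0+jg)\le S_1((j+L)g)+\e.$$
The functions $S_1(jg)$ increase with $j\ge0$. They are bounded in $C^\alpha$ by Lemma \ref{holder}, since $\min(jg)=0$. Hence they converge uniformly as $j\to\infty$. We can thus fix $j$ with $\diam S_1(\mathcal K+jg)\le6\e$ in $E$.

\emph{Step 2. The control.} Replace $W$ by the path $h_t=(1\wedge t/\tau)\,j\,(g-\int g)$, where $0<\tau<1$. For $u_0\in C^1$, the functions $u_0+h_t\pm Ct$ are super- and subsolutions on $[0,\tau]$, with $C$ independent of $\tau$. So the solution at time $\tau$ tends to $u_0+jg$ in $E$ as $\tau\to0$. By contraction and density, this holds uniformly for $u_0\in\mathcal K$. For small $\tau$, the image of $\mathcal K$ at time $2$ therefore has diameter at most $7\e$.

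\emph{Step 3. Comparison with the noise.} The solution depends continuously on the path, and by contraction it does so uniformly for $u_0\in\mathcal K$. So the diameter is at most $8\e$ for all paths in a neighborhood of $h$ in $C([0,2];C^2)$. This neighborhood has positive probability by Lemma \ref{supp}.
\end{proof}

\section{The proofs of Theorems \ref{main1} and \ref{main2}}

\subsection{Several estimates for the conservation law}
In this subsection $u$ solves \eqref{par} with smooth $u_0\in L^1_0$. No constant depends on $\nu$, $n$, $T$ or $u_0$. We write $V(u)=1+\|u\|_4^4$.

Fix $0\le\psi_0\in C_c^\infty(0,1)$ with $\int\psi_0=1$ and $\psi_0\ge1$ on $[\frac14,\frac34]$. For an interval $I=(\xi_0,\xi_0+\ell)$, put
$$\psi(\xi)=\ell^{-1}\psi_0\big((\xi-\xi_0)/\ell\big),\qquad \rho_I(v)=\int_{-\infty}^v\psi(\xi)\,\dd\xi.$$
For a symmetric positive definite matrix $M$ with least eigenvalue $\mu$, define
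$$\delta=\sup_{\tau\in\R,\,k\in\Gamma}\frac1\ell\int_I\frac{|Mk|^2\,\dd\xi}{|Mk|^2+(\tau+k\cdot a(\xi))^2},\qquad \gamma=\frac{1+\ell\sup_I|M^{-1}a'|}{\mu\ell^2}.$$

\begin{lem}\label{avg}
With a constant $C$ independent of $I$, $M$ and $z$,
\begin{multline*}
\E\int_0^T\|D_z\rho_I(u_t)\|_2^2\,\dd t\le C\big(\delta+\gamma|z|^{1/2}\big)\,\E\int_0^T|\{u_t>\xi_0\}|\,\dd t\\
+C\gamma|z|^{1/2}\ell\int(u_0-\xi_0)_+\,\dd x.
\end{multline*}
\end{lem}

The proof is given at the end of the paper. We now choose $M$. Put $m=3$ under (P) and $m=1$ under (D).

\begin{lem}\label{window}
\begin{enumerate}
\item For each $\e>0$ and all large $R$, there is $M$ such that $\delta\le\e$ and $\gamma\le C_\e R^{-m}$ for $I=(R,2R)$.
\item There are $b_0\in(0,1]$ and $q>0$ such that $\delta\le C\theta^{b_0}$ and $\gamma\le CK^q\theta^{-2}$ for $I=(-2K,2K)$ and $M=\theta\,\mathrm{Id}$, whenever $K\ge1\ge\theta>0$.
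\end{enumerate}
\end{lem}

\begin{proof}
Assume (P), and let $D$ be the degree of $a$. The Remez inequality states that
$$|\{\xi\in I:|p(\xi)|\le\eta\sup_I|p|\}|\le4|I|\eta^{1/D}$$
for nonzero polynomials $p$ of degree at most $D$.

For $I=(R,2R)$ with $R\ge1$, define $M_R$ by $|M_Rk|^2=R\int_I(k\cdot a')^2\,\dd\xi$. Rescale $I$ to $(1,2)$ and use the equivalence of norms on polynomials of bounded degree. This gives
$$|M_Rk|\ge cR|k|,\qquad \sup_I|k\cdot a'|\le CR^{-1}|M_Rk|,\qquad \sup_I|\tau+k\cdot a|\ge c|M_Rk|,$$
where the first bound uses the linear independence in (P). Take $M=\theta M_R$ with $\theta\le1$. Then $\gamma\le C\theta^{-2}R^{-3}$. The integrand in $\delta$ is at most $\theta$ where $|\tau+k\cdot a|\ge\theta^{1/2}|M_Rk|$. So the Remez inequality gives $\delta\le\theta+C\theta^{1/(2D)}$, which proves (1).

For (2), note that $\sup_I|\tau+\omega\cdot a|\ge c$ for all unit vectors $\omega$. The same splitting bounds $\delta$, and the bound on $\gamma$ follows from the growth of $a'$.

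Assume (D). Then (2) follows by the same splitting. For (1), take $M=\theta R\,\mathrm{Id}$ with $\theta R\ge1$. The preimage under $\omega\cdot a$ of an interval of length $\theta R$ has measure at most $C\theta R$. Summing over such intervals gives $\delta\le C\theta$. Finally, $\gamma\le C\theta^{-2}R^{-1}$.
\end{proof}

The following is our Lyapunov estimate.

\begin{lem}\label{mom}
For $p\ge3$,
\begin{equation}\label{lyap}
\E\int_0^T\|u_t\|_p^p\,\dd t\le C_p\big(T+\|u_0\|_{p+2-m}^{p+2-m}\big).
\end{equation}
Under {\rm(P)}, we also have $\int_{1/2}^1\E V(u_t)\,\dd t\le C$.
\end{lem}

\begin{proof}
\emph{Step 1. A deterministic inequality.} Let $R$ run over $2^jR_0$, $j\ge0$. For $v\in L^p_0$, put
$$Q_R^\pm(v)=\int\|D_z\rho_{(R,2R)}(\pm v)\|_2^2\,\dd z\ \ge\ 2\,|\{\pm v\ge2R\}|\;|\{\pm v\le R\}|.$$
We claim that, with $C_p$ independent of $R_0$,
\begin{equation}\label{det}
\|v\|_p^p\le C_p\Big(R_0^p+\sum_RR^p\big(Q_R^+(v)+Q_R^-(v)\big)\Big).
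\end{equation}
By symmetry we may assume that $|\{v\le0\}|\ge\frac12$. Then $|\{v\ge2R\}|\le Q_R^+$ for every $R$, so $\|v_+\|_p^p$ is bounded as in \eqref{det}.

Since $v$ has zero mean, $\|v_-\|_1\le\|v_+\|_p$. For $R\ge2\|v_+\|_p$ we therefore have $|\{-v>R\}|\le\frac12$, and hence $|\{-v\ge2R\}|\le Q_R^-$. The lower levels contribute at most $C_p(R_0^p+\|v_+\|_p^p)$ to $\|v_-\|_p^p$. This proves \eqref{det}.

\emph{Step 2. Absorption.} The function $-u$ solves an equation of the same type, with velocity $a(-\xi)$. Apply Lemmas \ref{avg} and \ref{window}(1) to $\pm u$, and insert the result in \eqref{det}. We use the elementary bounds
$$\sum_RR^p|\{|v|>R\}|\le2\|v\|_p^p,\qquad \sum_RR^{p+1-m}(|\xi|-R)_+\le2|\xi|^{p+2-m}.$$
For large $R_0$ we obtain
$$\E\int_0^T\|u_t\|_p^p\,\dd t\le C_pR_0^pT+C_p(\e+C_\e R_0^{-m})\,\E\int_0^T\|u_t\|_p^p\,\dd t+C_pC_\e\|u_0\|_{p+2-m}^{p+2-m}.$$
The left side is finite by Theorem \ref{known}. Choosing $\e$ small and then $R_0$ large gives \eqref{lyap}.

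\emph{Step 3. Coming down from infinity.} We argue as in \cite{MW}. Assume (P), and put $y(t)=\E V(u_t)$ and $Y(t)=\int_t^1y(s)^{5/4}\,\dd s$. The proof of \eqref{lyap} applies on $[t,1]$ with initial datum $u_t$. Taking $p=5$ and using Jensen's inequality, we get
$$Y(t)\le Cy(t)=C(-Y'(t))^{4/5}.$$
Thus $(Y^{-1/4})'\ge c$ on $(0,1)$, and so $Y(\frac12)\le C$.
\end{proof}

\begin{lem}\label{reg}
There is $\alpha\in(0,1)$ such that, for $T\ge1$ and $N\ge1$,
$$\frac1T\,\E\int_0^T\|u_t-F_Nu_t\|_1\,\dd t\le CV(u_0)N^{-\alpha}.$$
\end{lem}

\begin{proof}
By \eqref{lyap} with $p=3$, we have $\frac1T\E\int_0^T\|u_t\|_2^2\,\dd t\le CV(u_0)$. For $I=(-2K,2K)$, the weight satisfies $\psi\ge1/(4K)$ on $[-K,K]$. Truncating $u$ at $\pm K$ gives
$$\|D_zu\|_1\le4K\|D_z\rho_I(u)\|_2+2K^{-1}\|u\|_2^2.$$
Lemmas \ref{avg} and \ref{window}(2) and the Cauchy--Schwarz inequality now yield
$$\frac1T\,\E\int_0^T\|D_zu_t\|_1\,\dd t\le CV(u_0)\Big(K^{-1}+K^{q/2+2}\big(\theta^{b_0/2}+\theta^{-1}|z|^{1/4}\big)\Big).$$
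For $|z|\le1$, take $\theta=|z|^{1/8}$ and $K=|z|^{-\alpha}$, where $\alpha=b_0/(8q+48)$. The right side is then at most $CV(u_0)|z|^\alpha$. For $|z|>1$ the same bound follows from the moment estimate. Integrate against $F_N(z)$ and use \eqref{fejer}.
\end{proof}

\subsection{The proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $u_0,v_0\in L_0^1$ be smooth, and fix $\kappa<\alpha/(2r+d+4)$. For large $T$, take $N=\lfloor T^{1/(2r+d+4)}\rfloor$. By Proposition \ref{feedback} and Lemma \ref{reg}, the equation \eqref{par} satisfies
\begin{equation}\label{twopt}
\W\big(P_T(u_0,\cdot),P_T(v_0,\cdot)\big)\le C\big(V(u_0)+V(v_0)\big)T^{-\kappa}
\end{equation}
for all large $n$, with $C$ independent of $\nu$ and $n$. For bounded $T\ge1$ this is trivial.

Let $\nu=1/n\to0$. By Theorem \ref{known}, \eqref{twopt} holds for \eqref{CL} for almost every $T\ge1$, and then for all $T\ge1$ by continuity. By contraction it extends to $u_0,v_0\in L^4_0$. Lemmas \ref{mom} and \ref{reg} pass to the limit by Fatou's lemma. The last bound in Lemma \ref{mom} extends in the same way to every $u_0\in L_0^1$.

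Put $\pi_T=\frac1T\int_0^TP_t(0,\cdot)\,\dd t$. By these two lemmas, the functional
$$V(u)+\sum_{j\ge0}2^{j\alpha/2}\|u-F_{2^j}u\|_1$$
has bounded expectation under $\pi_T$ for $T\ge1$. Its sublevel sets are compact in $L_0^1$. The Krylov--Bogoliubov theorem thus gives an invariant measure $\pi$ with $\pi(V)<\infty$. Integrating \eqref{twopt} against $\pi(\dd v_0)$ proves the first estimate. By density and contraction, $P_t(u_0,\cdot)\to\pi$ for every $u_0\in L_0^1$, so $\pi$ is unique.

Assume (P), and let $u_0\in L^1_0$. There is $s\in[\frac12,1]$ with $\E V(u_s)\le C$. For $t\ge2$, the Markov property gives
$$\W(P_t(u_0,\cdot),\pi)\le C\,\E V(u_s)\,(t-s)^{-\kappa}\le Ct^{-\kappa}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
(1) The events $\{\diam\Phi_{3j,3j+3}(E)\le\e\}$, $j\in\Z$, are independent. By Proposition \ref{irred} they have the same positive probability. Almost surely they occur for arbitrarily large positive and negative $j$, for every rational $\e>0$. Both limits follow by contraction.

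For each $t$, the closures of the sets $\Phi_{s,t}(E)$ are nested, and they shrink to one point $U_t$ as $s\to-\infty$. The process $U$ is the only solution defined on $\R$. It is stationary and adapted, so its law $\pi$ is invariant. The first limit shows that there is no other invariant measure.

(2) We have $\E\,\Xi<\infty$ by \eqref{ham}. Applying Lemma \ref{holder} on $[t-1,t]$ and using \eqref{fejer}, we find that every solution satisfies
$$\E\osc u_t\le C,\qquad \E\osc(u_t-F_Nu_t)\le CN^{-\alpha},\qquad t\ge1.$$
Apply Proposition \ref{feedback} to the initial data $u_1,v_1$, with $N=\lfloor T^{1/(2r+d+4)}\rfloor$, and take expectations. For large $T$ this gives
$$\sup_{u_0,v_0\in E}\W\big(P_{T+1}(u_0,\cdot),P_{T+1}(v_0,\cdot)\big)\le CN^{-\alpha}\log N\le CT^{-\kappa}.$$
Integrating against $\pi(\dd v_0)$ finishes the proof.
\end{proof}

We still have to prove the averaging estimate. Put $f=1_{u>\xi}$ and $G^2=\sum_{|k|\le n}b_k^2e_k^2$, which is bounded uniformly in $n$.

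\begin{proof}[Proof of Lemma \ref{avg}]
\emph{Step 1. A kernel.} Define
$$\lambda_k(\xi)=|Mk|+\nu|k|^2+ik\cdot a(\xi),\qquad J_t(x,\xi)=\psi(\xi)\sum_{k\in\Gamma}(e^{ik\cdot z}-1)e^{-t\lambda_k(\xi)+ik\cdot x}.$$
Let $p_t$ be the function on $\T^d$ with Fourier coefficients $e^{-t|Mk|}$. It is the periodization of $(\det M)^{-1}\mathsf P_t(M^{-1}x)$, where $\mathsf P_t$ is the Poisson kernel of $\R^d$. Hence $\|p_t\|_1=1$ and $\|M\nabla p_t\|_1\le C/t$. It follows that
$$\|D_zp_t\|_1\le\min\Big(2,\frac{C|z|}{\mu t}\Big)\le C\Big(\frac{|z|}{\mu t}\Big)^{1/2}.$$
Also $\|p_t-1\|_1\le Ce^{-\mu t}$. This is trivial for $\mu t\le1$, and follows by summing the Fourier series otherwise.

The function $J_t(\cdot,\xi)$ equals $\psi(\xi)$ times
$$D_zp_{t/3}*p_{t/3}*(p_{t/3}-1),$$
convolved with a heat kernel and translated by $ta(\xi)$. The derivative $\partial_\xi$ either falls on $\psi$ or produces the operator $-t(M^{-1}a')\cdot M\nabla$, which we apply to the middle factor. Put
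$$\omega(t)=\big(|z|/(\mu t)\big)^{1/2}e^{-\mu t/3},\qquad\text{so that}\quad\int_0^\infty\omega\,\dd t=C|z|^{1/2}/\mu.$$
Since $\psi\le C/\ell$ and $|\psi'|\le C/\ell^2$, we obtain
\begin{equation}\label{ker}
\|J_t(\cdot,\xi)\|_1\le C\psi(\xi)\min(1,\omega(t)),\qquad \|\partial_\xi J_t(\cdot,\xi)\|_1\le C\mu\gamma\,\omega(t)\,1_I(\xi).
\end{equation}

\emph{Step 2. A decomposition.} Fix $t$ and $k$, and let $\varphi(s,y,\xi)=\psi(\xi)e^{-(t-s)\lambda_k(\xi)-ik\cdot y}$. Then
$$(\partial_s+a\cdot\nabla_y+\nu\Delta_y)\varphi=|Mk|\varphi.$$
Apply It\^o's formula on $[0,t]$ to $\int\!\int_{-\infty}^{u_s(y)}\varphi\,\dd\xi\,\dd y$ and integrate by parts in $y$. Multiplying by $e^{ik\cdot z}-1$ and letting $k$ vary, we get
$$D_z\rho_I(u_t)=X_1+X_2+Y_1+Y_2,$$
where
\begin{align*}
\widehat X_1(t,k)&=(e^{ik\cdot z}-1)\int_0^t\!\!\int\psi(\xi)|Mk|e^{-(t-s)\lambda_k(\xi)}\widehat f_s(k,\xi)\,\dd\xi\,\dd s,\\
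X_2(t,x)&=\sum_{|k|\le n}b_k\int_0^t\!\!\int J_{t-s}(x-y,u_s(y))\,e_k(y)\,\dd y\,\dd B_k(s),\\
Y_1(t,x)&=\iint J_t(x-y,\xi)f_0(y,\xi)\,\dd y\,\dd\xi,\\
Y_2(t,x)&=\int_0^t\!\!\int\partial_\xi J_{t-s}(x-y,u_s(y))\big(\tfrac12G^2-\nu|\nabla u_s|^2\big)(y)\,\dd y\,\dd s.
\end{align*}
Since $|D_z\rho_I(u)|\le1$, we have pointwise
\begin{equation}\label{split}
|D_z\rho_I(u)|^2\le|X_1+X_2|^2+2|Y_1+Y_2|.
\end{equation}
We now bound the four terms. Write
$$\Theta=\E\int_0^T|\{u_t>\xi_0\}|\,\dd t,\qquad \Theta_0=\ell\int(u_0-\xi_0)_+\,\dd x.$$

\emph{Step 3. The square integrable terms.} Extend $f$ by zero outside $[0,T]$ and take the Fourier transform in time. The multiplier in $X_1$ becomes $|Mk|/(i\tau+\lambda_k(\xi))$. Use the Cauchy--Schwarz inequality with respect to $\psi\,\dd\xi$, Plancherel's theorem, and $\int\psi f^2\,\dd\xi\le1_{u>\xi_0}$. This gives
$$\E\int_0^T\|X_1\|_2^2\,\dd t\le C\delta\,\Theta.$$

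For $X_2$, fix $t$ and a function $v$, and let $\mathcal Jg(x)=\int J_t(x-y,v(y))g(y)\,\dd y$. Its adjoint is $\mathcal J^*h(y)=Z(y,v(y))$, where $Z(y,\xi)=\int J_t(x-y,\xi)h(x)\,\dd x$. We have $\sup_\xi Z^2\le2\int|Z||\partial_\xi Z|\,\dd\xi$. By Young's inequality and \eqref{ker},
$$\|\mathcal J^*h\|_2^2\le2\|h\|_2^2\int\|J_t(\cdot,\xi)\|_1\|\partial_\xi J_t(\cdot,\xi)\|_1\,\dd\xi\le C\mu\gamma\,\omega(t)\|h\|_2^2.$$
Since $\mathcal Jg=\mathcal J(g1_{v\in I})$, It\^o's isometry yields
$$\E\int_0^T\|X_2\|_2^2\,\dd t\le C\gamma|z|^{1/2}\,\E\int_0^T\!\!\int G^21_{u\in I}\,\dd x\,\dd t\le C\gamma|z|^{1/2}\Theta.$$

\emph{Step 4. The integrable terms.} We have $\rho_I(v)\le C(v-\xi_0)_+/\ell$ and $1/(\mu\ell^2)\le\gamma$. So \eqref{ker} gives
$$\int_0^T\|Y_1\|_1\,\dd t\le C\gamma|z|^{1/2}\Theta_0.$$

Next apply It\^o's formula to $\int\eta(u)\,\dd x$, where $\eta\in C^2$ vanishes on $(-\infty,\xi_0]$ and $0\le\eta''\le1_I$. Such an $\eta$ satisfies $0\le\eta(v)\le\ell(v-\xi_0)_+$. Letting $\eta''$ increase to $1_I$, we get
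$$\E\int_0^T\!\!\int1_{u\in I}\,\nu|\nabla u|^2\,\dd x\,\dd t\le\Theta_0+C\Theta.$$
By \eqref{ker} again,
$$\E\int_0^T\|Y_2\|_1\,\dd t\le C\gamma|z|^{1/2}(\Theta+\Theta_0).$$
Inserting the four bounds into \eqref{split} proves the lemma.
\end{proof}

\end{document}
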